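\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\p}{\partial}
\newcommand{\cl}{c_{\mathrm{lin}}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\Sys}{\mathrm{Sys}}

\newtheorem{thm}{\sc Theorem}[section]
\newtheorem{cor}[thm]{\sc Corollary}
\newtheorem{lem}[thm]{\sc Lemma}
\newtheorem{prop}[thm]{\sc Proposition}
\newtheorem{rem}[thm]{\sc Remark}
\newtheorem{que}[thm]{\sc Question}
\numberwithin{equation}{section}

\title{On the linear cylindrical capacity of convex bodies without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gluskin and Ostrover showed that a centrally symmetric convex body in $\R^{2n}$ can be moved by a linear symplectic map into a cylinder whose capacity is at most a universal multiple of the Ekeland--Hofer--Zehnder capacity of the body. We prove that this fails without symmetry, and that the optimal factor is $4\log n+O(1)$. We also prove the sharp bound $n$ for the systolic index of an arbitrary convex body. Both proofs cut a systole open at markers which are free to move.
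\end{abstract}

\section{Introduction}

The work of Gluskin and Ostrover \cite{GO16} on the asymptotic equivalence of symplectic capacities leaves the following question open.

\begin{que}\label{que:GO}
Is there a constant $C$, independent of $n$, such that $\cl(K)\leq C\,c(K)$ for every convex body $K\subset\R^{2n}$?
\end{que}

A convex body is a compact convex set with nonempty interior. We write $c(K)$ for its Ekeland--Hofer--Zehnder capacity, which is the minimal action of a generalized closed characteristic on $\p K$. Characteristics with this action are called systoles. The linear cylindrical capacity of $K\subset\R^{2n}=\C^n$ is
\[
\cl(K):=\inf\big\{\pi r^2 \mid \Phi(K)\subset\{|z_1|\leq r\}\text{ for some affine symplectic map }\Phi\big\}.
\]
The inequality $c(K)\leq\cl(K)$ always holds. Question \ref{que:GO} thus asks whether $c$, which is invariant under all symplectomorphisms, is determined by linear algebra up to a universal factor.

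For centrally symmetric bodies the answer is yes by \cite{GO16}, see also \cite{AK18} for improved constants. For general bodies, John's theorem gives $\cl(K)\leq 4n^2c(K)$, as in Viterbo's work \cite{Vit00}. We know of no earlier upper bound that grows more slowly than a power of $n$, and of no earlier example in which the ratio is unbounded.

The main goal of this paper is to answer Question \ref{que:GO} and to find the optimal factor up to an additive constant. Let $H_n:=1+\frac12+\dots+\frac1n$, and let
\[
K_n:=\mathrm{conv}\big\{(e^{2\pi it},e^{4\pi it},\dots,e^{2n\pi it})\mid t\in\R\big\}\subset\C^n
\]
be the convex hull of the trigonometric moment curve.

\begin{thm}\label{thm:linear}
Every convex body $K\subset\R^{2n}$ satisfies
\[
\cl(K)\leq(4H_n+24)\,c(K).
\]
On the other hand, $\cl(K_n)\geq(4H_n-6)\,c(K_n)$. In particular, the answer to Question \ref{que:GO} is negative, and the supremum of $\cl/c$ over convex bodies in $\R^{2n}$ is $4\log n+O(1)$.
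\end{thm}

The usual way of passing from symmetric to general bodies is the Rogers--Shephard inequality, by which the volume radius of the difference body $K-K$ is at most four times that of $K$. The analogous statement for the capacity is false.

\begin{cor}\label{cor:RS}
With the supremum taken over all convex bodies in $\R^{2n}$,
\[
8H_n-12\;\leq\;\sup_K\frac{c(K-K)}{c(K)}\;\leq\;16H_n+96.
\]
\end{cor}

Our argument loosely resembles an idea of Kang \cite{Kan23}. To find a Reeb chord with distinct endpoints, he realizes the capacity of a convex domain by a systole and slits a Floer cylinder asymptotic to it, so that the closed orbit is turned into a chord. The decisive point is that convexity allows him to put the marker on the systole wherever he likes. We work in Clarke's dual variational problem, where no smoothness is needed, and we use all positions of a marker at once. There are three steps.

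\begin{enumerate}[(1)]
\item In Section \ref{sec:open}, we open a loop by multiplying its velocity by $1+\cos(2\pi kt-\theta)$. This weight vanishes at $k$ equally spaced markers, whose position is set by $\theta$. As $\theta$ varies, the gap between the endpoints of the resulting path traces an ellipse, and this ellipse determines a linear cylinder containing $K$. Hence the $k$-th harmonic of a loop of unit length has action at most $1/(k\,\cl(K))$.
\item In Section \ref{sec:upper}, we choose the time parameter so that the harmonics of order greater than $n$ together contribute at most $6/\cl(K)$. Summing over $k$ gives the upper bound.
\item In Section \ref{sec:lower}, we use the Fej\'er kernel to build a loop for $K_n$ which nearly attains the bound of Step 1 for all $k\ll n$ simultaneously.
\end{enumerate}

\begin{rem}\label{rem:intro}
We add three comments on the scope of Theorem \ref{thm:linear}.
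\begin{enumerate}[(a)]
\item One may define $\cl$ using the area of the projection of $\Phi(K)$ to the $z_1$-plane in place of $\pi r^2$. By John's theorem this changes $\cl$ by a factor of at most $4$, so the optimal factor still has order $\log n$.
\item The loss is governed by the asymmetry of $K$. If $-K\subset sK$, then
\begin{equation}\label{eq:asym}
\cl(K)\leq\big(16\log(1+s)+5\big)\,c(K),
\end{equation}
see Section \ref{sec:upper}. The case $s=1$ is the theorem of \cite{GO16}, with a worse constant. The order $\log s$ is optimal: the centroid of $K_n$ is the origin, and hence $-K_n\subset 2nK_n$.
\item Both $c$ and $\cl$ are continuous in the Hausdorff distance, so there are also smooth and strictly convex counterexamples.
\end{enumerate}
We do not determine the bounded term in Theorem \ref{thm:linear}, nor the leading constant in Corollary \ref{cor:RS}.
\end{rem}

We also settle a second problem, on how many systoles a convex body can have. Let $c(K)=c_1(K)\leq c_2(K)\leq\cdots$ be the spectral invariants of Ekeland and Hofer \cite{EH87}, recalled in Section \ref{sec:clarke}. By \cite{Mat24}, they agree with the capacities of Gutt and Hutchings \cite{GH18}. The largest $k$ with $c_k(K)=c_1(K)$ is the systolic index of $K$ studied by Matijevi\'c \cite{Mat25}.

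If $\p K$ is smooth and strictly convex, the systolic index is at most $n$, with equality exactly when the characteristic flow is Zoll, see \cite{EH87,GGM21}. The proof evaluates systoles at a marker, which embeds the space of systoles into $\p K$. This breaks down for nonsmooth bodies, on which systoles may meet. For such bodies, \cite{Mat25} gives an upper bound that is polynomial in $n$, and the bound $n$ under additional hypotheses.

\begin{thm}\label{thm:index}
Let $K\subset\R^{2n}$ be any convex body.
\begin{enumerate}[(a)]
\item We have $c_1(K)<c_{n+1}(K)$, i.e.~the systolic index of $K$ is at most $n$.
\item If $c_1(K)=c_n(K)$, then every point of $\p K$ lies on a systole.
\end{enumerate}
\end{thm}

The ball shows that (a) is sharp. For $n\geq2$, the polydisk with equal radii shows that the converse of (b) is false.

We finally record some sources of our arguments. The closest relative of Theorem \ref{thm:linear} is the work of Charikar, Makarychev, and Makarychev \cite{CMM07}. They used Fourier analysis and Grothendieck's inequality to compare the maximum acyclic subgraph of a directed graph with its cut norm, and found a gap logarithmic in the number of vertices. Acyclic subgraphs are related to capacities of simplices by Leipold and Vallentin \cite{LV24}. Our estimate depends on the dimension rather than on the number of facets, and has the optimal leading constant. The logarithm itself goes back to the triangular projection of Kwapie\'n and Pe{\l}czy\'nski \cite{KP70}. Rearranging the velocity of a dual minimizer is a device of Haim-Kislev \cite{HK19}, and Lemma \ref{lem:circle} is modeled on Choquet's argument \cite{Cho45} for harmonic extensions of convex curves.

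\section{Preliminaries}\label{sec:prelim}

We write $\langle\cdot,\cdot\rangle$ for the real inner product on $\C^n$ and set $\omega(v,w):=\langle iv,w\rangle$. Integrals without limits are taken over $S^1=\R/\Z$. Both $c$ and $\cl$ are invariant under translations, so we assume that the origin is an interior point of $K$. The support function of $K$ is $h_K(v):=\max_{x\in K}\langle x,v\rangle$.

\subsection{Clarke's dual principle}\label{sec:clarke}

For $z\in H^1(S^1,\C^n)$, we set
\[
\A(z):=\frac12\int\omega(z,\dot z)\,dt,\qquad \ell(z):=\int h_K(-i\dot z)\,dt,\qquad \Psi(z):=\frac14\int h_K(-i\dot z)^2dt.
\]
The action $\A$ and the length $\ell$ do not change under translations and orientation-preserving reparametrizations. A generalized closed characteristic is a nonconstant Lipschitz loop $x$ in $\p K$ such that $-i\dot x(t)$ lies in the outer normal cone of $K$ at $x(t)$ for almost every $t$. Let
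\[
\mathcal{M}:=\Big\{z\in H^1(S^1,\C^n)\;\Big|\;\int z\,dt=0,\ \A(z)=1\Big\},
\]
and let $\Sys(K)$ be the set of minimizers of $\Psi$ on $\mathcal M$. We use the following form of Clarke's principle \cite{Cla79}, see \cite{AO14} for nonsmooth bodies.

\begin{prop}\label{prop:clarke}
The minimum of $\Psi$ on $\mathcal M$ is attained and equals $c(K)$. For every $z\in\Sys(K)$, some translate of $\sqrt{c(K)}\,z$ is a systole on $\p K$.
\end{prop}

Reparametrizing a loop so that $h_K(-i\dot z)$ is constant, we deduce
\begin{equation}\label{eq:isoper}
4c(K)\,\A(z)\leq\ell(z)^2\qquad\forall z\in H^1(S^1,\C^n).
\end{equation}
By the Cauchy--Schwarz inequality, each $z\in\Sys(K)$ attains equality in \eqref{eq:isoper} and satisfies $h_K(-i\dot z)=2\sqrt{c(K)}$ almost everywhere. Inscribed polygons converge to $z$ in $H^1$, and therefore
\begin{equation}\label{eq:polygons}
\frac1{4c(K)}=\sup\big\{\A(z)\mid z\text{ is a closed polygon with }\ell(z)=1\big\}.
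\end{equation}

The circle acts on loops by time shifts. For an $S^1$-space $X$, let $e\in H^2_{S^1}(X;\Q)$ be the Euler class in Alexander--Spanier cohomology. The Fadell--Rabinowitz index \cite{FR78} is $\ind(X):=\inf\{k\geq0\mid e^k=0\}$. It does not decrease under equivariant maps, and $\ind(S^{2n-1})=n$ for the Hopf action. We define
\[
c_k(K):=\inf\big\{a>0\mid\ind\big(\{z\in\mathcal M\mid\Psi(z)<a\}\big)\geq k\big\}.
\]

\subsection{Linear cylinders}

For $\xi,\eta\in\C^n$, we define $P_{\xi,\eta}:\C^n\to\R^2$ by $P_{\xi,\eta}(x):=(\langle x,\xi\rangle,\langle x,\eta\rangle)$. This map is the first complex coordinate of a linear symplectic map if and only if $\omega(\xi,\eta)=1$, since the pairs with this property are exactly those that extend to a symplectic basis. By rescaling, $\cl(K)$ is therefore the largest constant for which the implication
\begin{equation}\label{eq:disk}
P_{\xi,\eta}(K)\text{ lies in a disk of radius }r\quad\Longrightarrow\quad\cl(K)\,|\omega(\xi,\eta)|\leq\pi r^2
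\end{equation}
holds for all $\xi,\eta$. The disk need not be centered at the origin. A square of side $w$ lies in a disk of radius $w/\sqrt2$, and hence
\begin{equation}\label{eq:square}
h_K(\xi)+h_K(-\xi)\leq w,\quad h_K(\eta)+h_K(-\eta)\leq w\quad\Longrightarrow\quad|\omega(\xi,\eta)|\leq\frac{\pi w^2}{2\,\cl(K)}.
\end{equation}

\subsection{Opening a loop at moving markers}\label{sec:open}

Let $z\in H^1(S^1,\C^n)$ and $u:=-i\dot z$, so that $\int u\,dt=0$. For $k\geq1$, we set
\[
\xi_k:=\int\cos(2\pi kt)\,u(t)\,dt,\qquad\eta_k:=\int\sin(2\pi kt)\,u(t)\,dt,\qquad\omega_k:=\omega(\xi_k,\eta_k).
\]
Then $u=2\sum_k(\xi_k\cos2\pi kt+\eta_k\sin2\pi kt)$. Up to a constant, $-iz$ equals the sum $\sum_k\frac1{\pi k}(\xi_k\sin2\pi kt-\eta_k\cos2\pi kt)$. Multiplication by $i$ preserves $\omega$, so Parseval's identity gives
\begin{equation}\label{eq:parseval}
\A(z)=\sum_{k\geq1}\frac{\omega_k}{\pi k}.
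\end{equation}

\begin{lem}\label{lem:open}
If $\ell(z)=1$, then $|\omega_k|\leq\pi/\cl(K)$ for every $k\geq1$.
\end{lem}
\begin{proof}
For $\theta\in\R$, we consider the path with velocity $(1+\cos(2\pi kt-\theta))\dot z(t)$. Since $u$ has mean zero, the gap between its endpoints, multiplied by $-i$, is
\[
\int\big(1+\cos(2\pi kt-\theta)\big)u(t)\,dt=\xi_k\cos\theta+\eta_k\sin\theta.
\]
The weight is nonnegative and $h_K$ is sublinear. Thus
\[
h_K(\xi_k\cos\theta+\eta_k\sin\theta)\leq\int\big(1+\cos(2\pi kt-\theta)\big)h_K(u(t))\,dt=1+\alpha\cos\theta+\beta\sin\theta,
\]
where $\alpha:=\int\cos(2\pi kt)h_K(u)\,dt$ and $\beta:=\int\sin(2\pi kt)h_K(u)\,dt$. The left-hand side is the support function of $P_{\xi_k,\eta_k}(K)$ in the direction $(\cos\theta,\sin\theta)$. The right-hand side is the support function of the unit disk centered at $(\alpha,\beta)$. As the inequality holds for every $\theta$, this disk contains $P_{\xi_k,\eta_k}(K)$, and \eqref{eq:disk} applies.
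\end{proof}

Note that Lemma \ref{lem:open} holds for every parametrization of the loop. We will make use of this freedom.

\section{Proofs of theorems}

\subsection{Proof of the upper bound in Theorem \ref{thm:linear}}\label{sec:upper}

We need Grothendieck's theorem in its factorization form, see \cite[Section 2]{Pis12}. There is a constant $K_G<2$ with the following property. If a real bilinear form $W$ on $\R^m$ satisfies $|W(a,b)|\leq M$ for all $a,b\in[-1,1]^m$, then there are probability vectors $(\lambda_j)$ and $(\mu_j)$ such that
\begin{equation}\label{eq:GT}
|W(a,b)|\leq K_GM\Big(\sum_j\lambda_ja_j^2\Big)^{1/2}\Big(\sum_j\mu_jb_j^2\Big)^{1/2}\qquad\forall a,b\in\R^m.
\end{equation}

\begin{lem}\label{lem:tail}
Every closed polygon of length $\ell=1$ has a parametrization for which
\[
\sum_{k\geq1}|\omega_k|\leq\frac{6\pi n}{\cl(K)}.
\]
\end{lem}
\begin{proof}
Let $iv_1,\dots,iv_m$ be the edges of the polygon, in order. Then $\sum_jv_j=0$ and $\sum_jh_K(v_j)=1$. For $a\in[-1,1]^m$ and $\xi=\sum_ja_jv_j$, we have $\pm\xi=\sum_j(1\pm a_j)v_j$, and so
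\[
h_K(\xi)+h_K(-\xi)\leq\sum_j(1+a_j)h_K(v_j)+\sum_j(1-a_j)h_K(v_j)=2.
\]
By \eqref{eq:square}, the form $W(a,b):=\omega(\sum_ja_jv_j,\sum_jb_jv_j)$ satisfies the hypothesis of Grothendieck's theorem with $M=2\pi/\cl(K)$. We take $(\lambda_j)$ and $(\mu_j)$ as in \eqref{eq:GT} and set
\[
\tau_j:=\tfrac13\big(\lambda_j+\mu_j+\tfrac1m\big)>0.
\]
These numbers sum to one. We parametrize the polygon by traversing the $j$-th edge at constant speed during an interval $I_j$ of length $\tau_j$. Then $u=v_j/\tau_j$ on $I_j$.

Consider the skew-symmetric form
\[
B(f,g):=\omega\Big(\int fu\,dt,\int gu\,dt\Big),\qquad f,g\in L^2(S^1,\R).
\]
If $a_j$ is the mean of $f$ over $I_j$, then $\int fu\,dt=\sum_ja_jv_j$ and $\sum_j\tau_ja_j^2\leq\|f\|_{L^2}^2$. Since $\lambda_j,\mu_j\leq3\tau_j$, it follows from \eqref{eq:GT} that the operator $T$ defined by $\langle Tf,g\rangle_{L^2}=B(f,g)$ has norm at most $3K_GM\leq12\pi/\cl(K)$. Moreover, $B$ factors through $\R^{2n}$, so $T$ has rank at most $2n$. Its trace norm is therefore at most $24\pi n/\cl(K)$.

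The functions $f_k:=\sqrt2\cos2\pi kt$ and $g_k:=\sqrt2\sin2\pi kt$ form an orthonormal system, and $B(f_k,g_k)=-B(g_k,f_k)=2\omega_k$. Hence
\[
4\sum_k|\omega_k|=\sum_k\big(|\langle Tf_k,g_k\rangle_{L^2}|+|\langle Tg_k,f_k\rangle_{L^2}|\big)
\]
is bounded by the trace norm of $T$. This proves the lemma.
\end{proof}

Let $z$ be a closed polygon with $\ell(z)=1$, parametrized as in Lemma \ref{lem:tail}. In \eqref{eq:parseval}, we apply Lemma \ref{lem:open} to the terms with $k\leq n$ and Lemma \ref{lem:tail} to the others. This gives
\[
\A(z)\leq\sum_{k=1}^n\frac1{k\,\cl(K)}+\frac1{\pi n}\sum_{k>n}|\omega_k|\leq\frac{H_n+6}{\cl(K)}.
\]
By \eqref{eq:polygons}, we conclude that $\cl(K)\leq4(H_n+6)\,c(K)$. \qed

\begin{proof}[Proof of \eqref{eq:asym}]
We rescale an element of $\Sys(K)$ to a loop $z$ with $h_K(u)=1$ almost everywhere and $\A(z)=1/(4c(K))$. Since $-K\subset sK$, we have $h_K(u)+h_K(-u)\leq1+s$. By \eqref{eq:square}, the function $V(t,t'):=\omega(u(t),u(t'))$ is bounded in absolute value by $\pi(1+s)^2/(2\cl(K))$. As $V$ is antisymmetric,
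\[
\omega_k=\frac12\iint V(t,t')\sin2\pi k(t'-t)\,dt\,dt',
\]
and Bessel's inequality yields $8\sum_k\omega_k^2\leq\|V\|_{L^\infty}^2$. For $N:=\lceil(1+s)^4\rceil$, the Cauchy--Schwarz inequality now gives
\[
\sum_{k>N}\frac{|\omega_k|}{\pi k}\leq\frac{\|V\|_{L^\infty}}{\pi\sqrt{8N}}\leq\frac{0.18}{\cl(K)}.
\]
Together with \eqref{eq:parseval} and Lemma \ref{lem:open}, this shows $\cl(K)\leq4(H_N+0.18)\,c(K)$. Finally, $s\geq1$ implies $N\leq\frac{17}{16}(1+s)^4$, and so $H_N\leq1.07+4\log(1+s)$.
\end{proof}

\subsection{Proof of the lower bound in Theorem \ref{thm:linear} and of Corollary \ref{cor:RS}}\label{sec:lower}

Let $\gamma(t):=(e^{2\pi ikt})_{1\leq k\leq n}$. For every $\xi\in\C^n$, the function $f_\xi(t):=\langle\gamma(t),\xi\rangle$ satisfies
\begin{equation}\label{eq:moments}
\int f_\xi\,dt=0,\qquad\int f_\xi^2\,dt=\tfrac12|\xi|^2.
\end{equation}
In particular, $h_{K_n}(\xi)=\max f_\xi>0$ for $\xi\neq0$. Thus $K_n$ is a convex body with the origin in its interior.

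\begin{lem}\label{lem:Kn}
We have $\cl(K_n)=\pi$, and $K_n-K_n$ contains the ball of radius $\sqrt2$.
\end{lem}
\begin{proof}
Since $K_n\subset\{|z_1|\leq1\}$, we have $\cl(K_n)\leq\pi$. Suppose that $P_{\xi,\eta}(K_n)$ lies in the disk of radius $r$ centered at $(\alpha,\beta)$. By \eqref{eq:moments},
\[
r^2\geq\int\big((f_\xi-\alpha)^2+(f_\eta-\beta)^2\big)dt\geq\tfrac12\big(|\xi|^2+|\eta|^2\big)\geq|\omega(\xi,\eta)|.
\]
Hence \eqref{eq:disk} holds with the constant $\pi$, and $\cl(K_n)=\pi$.

The oscillation of a function is at least twice its standard deviation. Therefore $h_{K_n-K_n}(\xi)=\max f_\xi-\min f_\xi\geq\sqrt2\,|\xi|$, which is the second claim.
\end{proof}

\begin{lem}\label{lem:fejer}
We have $(4H_n-6)\,c(K_n)\leq\pi$.
\end{lem}
\begin{proof}
Let $a_k:=1-\frac k{n+1}$, and let $z$ be a loop with
\[
u(t)=-i\dot z(t)=-2\big(a_ke^{2\pi ikt}\big)_{1\leq k\leq n}.
\]
The Fej\'er kernel $1+2\sum_{k=1}^na_k\cos2\pi kt$ is nonnegative. Consequently,
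\[
\langle\gamma(t'),u(t)\rangle=-2\sum_{k=1}^na_k\cos2\pi k(t-t')\leq1\qquad\forall t,t'\in S^1,
\]
and so $\ell(z)\leq1$. Let $\mathbf e_k$ be the $k$-th coordinate vector of $\C^n$. For $k\leq n$, we have $\xi_k=-a_k\mathbf e_k$ and $\eta_k=-ia_k\mathbf e_k$, and hence $\omega_k=a_k^2$. All higher harmonics vanish. By \eqref{eq:parseval},
\[
\pi\A(z)=\sum_{k=1}^n\frac{a_k^2}k=H_n-\frac{3n}{2(n+1)}\geq H_n-\frac32.
\]
The lemma now follows from \eqref{eq:isoper}.
\end{proof}

Lemmas \ref{lem:Kn} and \ref{lem:fejer} give $\cl(K_n)\geq(4H_n-6)\,c(K_n)$, which completes the proof of Theorem \ref{thm:linear}. They also give
\[
c(K_n-K_n)\geq2\pi\geq(8H_n-12)\,c(K_n).
\]
If an affine symplectic map sends $K$ into $\{|z_1|\leq r\}$, then its linear part sends $K-K$ into $\{|z_1|\leq2r\}$. Thus $c(K-K)\leq4\cl(K)\leq(16H_n+96)\,c(K)$ for every $K$. This proves Corollary \ref{cor:RS}. \qed

\subsection{Proof of Theorem \ref{thm:index}}\label{sec:index}

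We again cut a systole at movable markers, but now we reorder the pieces instead of weighting them. For a loop $z$ and $r,s,t\in S^1$, let
\[
D_z(r,s,t):=\omega\big(z(s)-z(r),z(t)-z(s)\big)=\omega(z(r),z(s))+\omega(z(s),z(t))+\omega(z(t),z(r)).
\]
This is an alternating function of $(r,s,t)$, equal to twice the symplectic area of the inscribed triangle.

\begin{lem}\label{lem:triangle}
Let $z\in\Sys(K)$. Then $D_z(r,s,t)\geq0$ whenever $r<s<t<r+1$. Moreover, $D_z$ does not vanish identically, and $z(0)\neq0$.
\end{lem}
\begin{proof}
We cut out the arc $z|_{[r,t]}$ and restart it at the marker $s$. That is, we form the loop which, starting from $z(r)$, first follows the velocity $\dot z|_{[s,t]}$, then follows $\dot z|_{[r,s]}$, and otherwise agrees with $z$. This does not change $\Psi$. The two arcs are only translated, while the triangle spanned by their endpoints is replaced by one of opposite area. So the new loop has action $1-D_z(r,s,t)$. If $D_z(r,s,t)<0$, then centering and rescaling it would give an element of $\mathcal M$ on which $\Psi<c(K)$, which is impossible.

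Since $\A(z)=1$, the function $\omega(z(r),z(s))$ does not vanish identically. As $z$ has mean zero, this function equals $\int D_z(r,s,t)\,dt$. Hence $D_z\not\equiv0$.

Suppose that $z(0)=0$. Then $\omega(z(s),z(t))=D_z(0,s,t)\geq0$ for $0<s<t<1$. For every $r\in(0,1)$, the vectors $\int_0^rz$ and $\int_r^1z$ are opposite, and so
\[
\int_0^r\!\!\int_r^1\omega(z(s),z(t))\,dt\,ds=0.
\]
Thus $\omega(z(s),z(t))$ vanishes identically, a contradiction.
\end{proof}

Averaging over the positions of the three markers turns this into a strict inequality.

\begin{lem}\label{lem:circle}
Let $z\in\Sys(K)$, and let $\sigma=f+ig:S^1\to\C$ be a homeomorphism onto a round circle, traversed counterclockwise. Then
\[
\omega\Big(\int fz\,dt,\int gz\,dt\Big)>0.
\]
\end{lem}
\begin{proof}
The function $D_\sigma$ is alternating, and it is positive when $r<s<t<r+1$. By Lemma \ref{lem:triangle}, the continuous function $D_zD_\sigma$ is nonnegative on $(S^1)^3$ and is not identically zero. By cyclic symmetry,
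\[
0<\iiint D_zD_\sigma\,dr\,ds\,dt=3\iiint\omega(z(r),z(s))\,D_\sigma(r,s,t)\,dr\,ds\,dt.
\]
Two of the three terms of $D_\sigma$ are independent of $r$ or of $s$. They do not contribute, since $z$ has mean zero. What remains is
\[
3\iint\omega(z(r),z(s))\big(f(r)g(s)-g(r)f(s)\big)\,dr\,ds=6\,\omega\Big(\int fz\,dt,\int gz\,dt\Big).\qedhere
\]
\end{proof}

For $z\in\Sys(K)$, we set $v:=\int\cos(2\pi t)z\,dt$ and $w:=\int\sin(2\pi t)z\,dt$. Lemma \ref{lem:circle} gives $\omega(v,w)>0$, and hence
\begin{equation}\label{eq:first}
|v-\rho\,iw|^2=|v|^2+\rho^2|w|^2+2\rho\,\omega(v,w)>0\qquad\forall\rho\in[0,1].
\end{equation}
In particular, the Fourier coefficient $\hat z(1):=\int e^{-2\pi it}z\,dt=v-iw$ is nonzero. So $\Sys(K)$ lies in the invariant open set
\[
U:=\{z\in C^0(S^1,\C^n)\mid\hat z(1)\neq0\}.
\]
The map $F:U\to S^{2n-1}$ given by $F(z):=\hat z(1)/|\hat z(1)|$ is equivariant. Therefore $U\to U/S^1$ is a pullback of the Hopf bundle, and $\ind(U)\leq n$.

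From now on, $\Sys(K)$ carries the uniform topology. A sequence in $\mathcal M$ along which $\Psi\to c(K)$ is bounded in $H^1$, so a subsequence converges weakly in $H^1$ and uniformly. The action passes to the limit, and $\Psi$ is weakly lower semicontinuous. Thus the limit lies in $\Sys(K)$. This shows that $\Sys(K)$ is compact, and that
\begin{equation}\label{eq:nbhd}
\text{every $C^0$-neighborhood of $\Sys(K)$ contains $\{z\in\mathcal M\mid\Psi(z)<c(K)+\epsilon\}$ for some $\epsilon>0$.}
\end{equation}
Applying \eqref{eq:nbhd} to $U$, we obtain $c_{n+1}(K)\geq c(K)+\epsilon$. This proves (a).

\medskip

To prove (b), we consider
\[
X:=\big\{x=\sqrt{c(K)}\,z+b\;\big|\;z\in\Sys(K),\ b\in\C^n,\ x(S^1)\subset K\big\}.
\]
This is a compact invariant subset of $U$. Every $x\in X$ satisfies $\langle x,-i\dot z\rangle\leq h_K(-i\dot z)$, and both sides have integral $2\sqrt{c(K)}$. Hence equality holds almost everywhere, which means that $x$ is a systole on $\p K$. The map $X\to\Sys(K)$ sending $x$ to $z$ is equivariant and has convex fibers. It is surjective by Proposition \ref{prop:clarke}.

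\begin{lem}\label{lem:evaluation}
As maps $X\to\C^n\setminus\{0\}$, the evaluation $x\mapsto x(0)$ and $F|_X$ are homotopic.
\end{lem}
\begin{proof}
By \eqref{eq:first}, the map $F|_X$ is homotopic to $x\mapsto v$. For $\rho\in[0,1)$, the curve
\[
\sigma_\rho(t):=\frac{e^{2\pi it}}{1-\rho e^{2\pi it}}
\]
is a counterclockwise parametrization of a circle. By Lemma \ref{lem:circle}, the vector $G_\rho(z):=\int(\mathrm{Re}\,\sigma_\rho)\,z\,dt$ is nonzero. We have $G_0(z)=v$, and $1+2\rho\,\mathrm{Re}\,\sigma_\rho$ is the Poisson kernel. Therefore $G_\rho(z)\to z(0)/2$ as $\rho\to1$, uniformly on the compact set $\Sys(K)$. The limit is nonzero by Lemma \ref{lem:triangle}. So $F|_X$ is homotopic to $x\mapsto\sqrt{c(K)}\,z(0)=x(0)-b$.

Finally, $b$ is the mean of $x$ and thus lies in $K$. For $\rho\in[0,1)$, the point $\rho b$ is in the interior of $K$, whereas $x(0)\in\p K$. Hence $x(0)-\rho b$ never vanishes, and this completes the homotopy.
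\end{proof}

Assume that some point of $\p K$ lies on no systole. Then the evaluation map $X\to\p K$ misses this point and is null-homotopic. By Lemma \ref{lem:evaluation}, so is $F|_X:X\to S^{2n-1}$. In the Gysin sequence of the Hopf bundle, a generator of $H^{2n-1}(S^{2n-1};\Q)$ is mapped to $e^{n-1}$. By naturality, $e^{n-1}=0$ on $X/S^1$.

The map $X/S^1\to\Sys(K)/S^1$ is a surjection of compact metrizable spaces whose fibers are homeomorphic to convex sets. It induces an isomorphism in cohomology by the Vietoris--Begle theorem, see \cite[Chapter 6]{Spa66}. Thus $e^{n-1}=0$ on $\Sys(K)/S^1$. By tautness of Alexander--Spanier cohomology, $e^{n-1}$ also vanishes on a neighborhood of this set in $U/S^1$. Now \eqref{eq:nbhd} yields $c_n(K)>c_1(K)$. This proves (b) and completes the proof of Theorem \ref{thm:index}. \qed

\end{document}
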